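# Instanton expansion and connection problem for the radial Toda equations of type ADE

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the radial affine Toda equation of a simply laced simple Lie algebra, which is the isomonodromy equation of a linear system with two second order poles. As the time tends to zero, this system splits into two systems with one irregular pole each. From this splitting we prove that the level one tau functions are Fourier series of instanton partition functions, as predicted by Bonelli, Globlek and Tanzini. We then determine which boundary values give globally smooth solutions, confirming a formula of Fateev, and compute the connection constant of the tau function.

## 1 Introduction

This paper concerns the radial affine Toda equation of a simply laced simple Lie algebra $\mathfrak g$,
$$D^2\varphi=t^{1/h}\sum_{i=0}^{\ell}\alpha_i\,e^{(\alpha_i,\varphi)},\qquad D=t\frac{d}{dt}.\tag{1.1}$$
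Here $\varphi$ takes values in a Cartan subalgebra $\mathfrak h\cong\mathfrak h^*$, the roots have square length $2$, and $h$ is the Coxeter number. The roots $\alpha_1,\dots,\alpha_\ell$ are simple and $-\alpha_0$ is the highest root.

We write $a_{ij}=(\alpha_i,\alpha_j)$, $p^2=(p,p)$, and $\sum n_i\alpha_i=0$ with $n_0=1$. The root lattice is $Q$, the fundamental weights are $\omega_i$ (with $\omega_0=0$), and their sum is $\rho$. With $\varphi=-\sum\alpha_i\log\tau_i$, equation (1.1) follows from the system
$$D^2\log\tau_i=-t^{1/h}\prod_{j=0}^{\ell}\tau_j^{-a_{ij}},\qquad i=0,\dots,\ell.\tag{1.2}$$

For $\mathfrak{sl}_2$, (1.1) is a Painlevé III equation. In general it has two roles: it is expected to govern instanton counting in pure gauge theory, and it is the $tt^*$-Toda equation of $\mathfrak g$ [GH]. Each role has led physicists to an explicit formula. We prove both formulas. We know of no earlier proof of either in types D and E.

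### 1.1 Asymptotics and the instanton expansion of the tau functions

For $\sigma\in\mathfrak h$ put $\sigma_i=(\alpha_i,\sigma)+\delta_{i0}$.

**Boundary condition.** We say that $\sigma$ satisfies the boundary condition if $\operatorname{Re}\sigma_i>0$ for $i=0,\dots,\ell$.

Let $\mathsf G$ be the Barnes function, and put
$$\gamma(x)=\frac{\Gamma(x)}{\Gamma(1-x)},\qquad \mathcal B(p)=\prod_{\alpha}\frac1{\mathsf G(1+(\alpha,p))},$$
where the product is over all roots. Let $Z(p,t)=1+O(t)$ be Nekrasov's instanton partition function of the pure gauge theory at $\epsilon_1=-\epsilon_2=1$, with $t$ normalized as in Section 2.

**Theorem 1.1.** Let $\sigma$ satisfy the boundary condition and let $b\in\mathfrak h$.

(1) Equation (1.1) has a unique solution with $\varphi=(\sigma-\rho/h)\log t+b+o(1)$ as $t\to0^+$. It comes from a solution of (1.2) that is holomorphic on the universal cover of $\mathbb C^*$ and satisfies
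$$\tau_i=\mathcal B(\sigma)^{n_i}e^{-(\omega_i,b)}\,t^{\,n_i\sigma^2/2-(\omega_i,\sigma-\rho/h)}\,(1+o(1)).\tag{1.3}$$
We call $(\sigma,b)$ the boundary value of the solution.

(2) Put $\eta=b+\sum_{\alpha>0}\alpha\log\gamma((\alpha,\sigma))$. For every $i$ with $n_i=1$,
$$\tau_i(t)=\sum_{\lambda\in\omega_i+Q}e^{-(\lambda,\eta)}\;t^{(\lambda-\sigma)^2/2}\;\mathcal B(\lambda-\sigma)\,Z(\lambda-\sigma,t),\tag{1.4}$$
and the series converges absolutely for all $t\neq0$.

(3) If $\operatorname{Re}(\alpha,p)\notin\mathbb Z$ for all roots $\alpha$, then $Z(p,t)$ is an entire function of $t$.

For $\mathfrak{sl}_2$, (1.4) is the formula of Gamayun, Iorgov and Lisovyy [GIL], proved in [ILT, BS]. For $\mathfrak{sl}_N$ it was proposed in [BGrT, BGM], and it is taken as a hypothesis in [GGH]. Bonelli, Globlek and Tanzini [BGT] proposed it for all simple gauge groups and tested it at low instanton numbers. For convergence of $Z$ in type A, see [FM].

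### 1.2 The connection problem for the global solutions

A real solution of (1.1) is *global* if it is smooth on $0<t<\infty$. Put $\nu=\prod_j n_j^{n_j/h}$.

**Theorem 1.2.** Let $\sigma$ and $b$ be real, with $\sigma$ satisfying the boundary condition.

(1) The solution with boundary value $(\sigma,b)$ is global if and only if $\eta=0$, that is,
$$b=-\sum_{\alpha>0}\alpha\,\log\gamma((\alpha,\sigma)).\tag{1.5}$$

(2) In that case $\tau_0\sim\mathcal B(\sigma)\,t^{\sigma^2/2}$ as $t\to0$, and
$$\tau_0\sim\mathcal B(\rho/h)\;t^{\rho^2/2h^2}\exp\!\big(-h^2t^{1/h}/\nu\big)\qquad\text{as }t\to+\infty.\tag{1.6}$$

For $\mathfrak{sl}_2$, part (1) is due to McCoy, Tracy and Wu [MTW], and the constant problem was solved by Tracy [Tr]. For type A, see [TW, GuIL, Od]. Formula (1.5) was obtained for general $\mathfrak g$ by quantum field theory arguments [Fa]. Guest and Ho [GH] described the Stokes data for general $\mathfrak g$. Formula (1.5) depends on finer information, namely the connection matrix.

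### 1.3 The decomposition at $t=0$ and the scope of the results

The guiding idea comes from Wang and Xu [WX, Theorems 5.1 and 5.3]. They show that a system with two second order poles factorizes, as $t\to0$, into two systems with one irregular pole. Its connection matrix is then a product of their connection matrices with the boundary value in between. We use this idea in two ways.

1. In Section 4 we perform the gluing in representations of the affine Lie algebra. Each limiting system gives a vector, and $\tau_i$ is the pairing of the two vectors. We show that at level one these are sums of Whittaker vectors of the $W$-algebra.
2. In Sections 5 and 6 we perform the gluing for one column of the connection matrix, and compute that column for the limiting system.

We do not treat (1.4) for gauge groups that are not simply laced. We also do not treat $\sigma$ on the walls $\operatorname{Re}\sigma_i=0$, or the exponentially small terms at $t=\infty$.

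## 2 Preliminaries on affine algebras and Whittaker vectors

### 2.1 The affine Lie algebra

Let $G$ be the adjoint group and $T$ the torus with Lie algebra $\mathfrak h$. Take Chevalley root vectors $E_i,F_i$ for $\alpha_i,-\alpha_i$, with $[E_i,F_i]=\alpha_i$ for $0\le i\le\ell$. Put
$$\mathsf E=\sum E_i,\qquad \mathsf F=\sum F_i,\qquad q=e^{2\pi\mathrm i/h},\qquad c=e^{2\pi\mathrm i\rho/h}\in T.$$
Then $\operatorname{Ad}(c)\mathsf F=q^{-1}\mathsf F$, and $\mathsf F$ is regular semisimple [Ko1].

The affine algebra has generators $e_i=E_iz^{\delta_{i0}}$, $f_i=F_iz^{-\delta_{i0}}$ and $h_i=[e_i,f_i]$. Its simple roots are $\hat\alpha_i$, its null root is $\delta$, and its fundamental weights are $\Lambda_i$. For $\beta=\sum k_i\hat\alpha_i$, put $|\beta|=\sum k_i$ and $\beta(\sigma)=\sum k_i\sigma_i$. Thus $(\alpha+k\delta)(\sigma)=(\alpha,\sigma)+k$.

The reflections $s_i\sigma=\sigma-\sigma_i\alpha_i$ generate the affine Weyl group, which contains the translations by $Q$. We call $\sigma$ *non-resonant* if no $(\alpha,\sigma)$ is an integer.

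Let $L(\Lambda)$ be an integrable module with highest vector $v$. It has a symmetric bilinear form with $\langle v,v\rangle=1$ for which $e_i$ is adjoint to $f_i$. This form is positive definite on the real form of $L(\Lambda)$ [Kac, Ch. 11], and $\|\cdot\|$ denotes the associated Hermitian norm.

Write $X_{(k)}$ for $Xz^k$. Let $\pi_p$ be the Fock module of momentum $p$ over the modes $X_{(k)}$, $X\in\mathfrak h$. It carries the form for which $X_{(k)}$ is adjoint to $X_{(-k)}$ and the generating vector $v_p$ has square $1$.

If $n_i=1$, the Frenkel–Kac theorem [Kac, Ch. 14] gives
$$L(\Lambda_i)=\bigoplus_{\lambda\in\omega_i+Q}\pi_\lambda .$$
The $v_\lambda$ are the extremal vectors. Their weights are $\Lambda_i-\beta_\lambda$, where
$$\beta_\lambda=\omega_i-\lambda+\tfrac12(\lambda^2-\omega_i^2)\,\delta.\tag{2.1}$$

### 2.2 Whittaker vectors

These $L(\Lambda_i)$ are modules over the vertex algebra $V=L(\Lambda_0)$. The invariants $V^G$ lie in $\pi_0$, so they act on every $\pi_p$. For $u\in V^G$ of degree $d$, write $Y(u,z)=\sum u[k]z^{-k-d}$. Define the invariant polynomial $\bar u$ on $\mathfrak g$ by
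$$\tfrac1{d!}X_{(1)}^d\,u=\bar u(X)\,v_0 .$$

The algebra $V^G$ is the $W$-algebra of $\mathfrak g$ at central charge $\ell$. It has generators $u^1,\dots,u^\ell$ of degrees $d_1\le\dots\le d_{\ell-1}<d_\ell=h$ such that the $\bar u^a$ freely generate $\mathbb C[\mathfrak g]^G$; see [FKRW] and [FB, Ch. 15]. The invariants $\bar u^a$ with $a<\ell$ vanish at $\mathsf F$, because $\mathsf F$ is conjugate to $q^{-1}\mathsf F$. Since $\mathsf F$ is not nilpotent, we can normalize $\bar u^\ell(\mathsf F)=1$.

**Definition 2.1.** A *Whittaker vector* in $\pi_p$ is a series $W=\sum_{N\ge0}W_N$, with $W_N$ of degree $N$, such that
$$u^a[k]\,W=\delta_{a\ell}\,\delta_{k1}\,W\qquad(k\ge1).$$

**Lemma 2.2.** For very general $p$, a Whittaker vector is determined by $W_0$.

*Proof.* Identify all Fock modules as vector spaces. For $k>0$ and $R\to\infty$, the operator $u^a[k]$ on $\pi_{Rp}$ equals
$$R^{d_a-1}\big(\nabla\bar u^a(p)\big)_{(k)}+O(R^{d_a-2}).$$
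For regular $p$ the gradients form a basis of $\mathfrak h$. So for large $R$ the positive modes have no common kernel in a given degree $N>0$. This is a Zariski open condition on the momentum. ∎

Proposition 4.3 will give a Whittaker vector $W(p)$ with $W_0=v_p$. Its components are rational in $p$, regular at non-resonant $p$, and independent of the choice of normalized generators. We define
$$Z(p,t)=\sum_{N\ge0}(-1)^{hN}\,t^N\,\langle W_N(p),W_N(p)\rangle.\tag{2.2}$$
The Weyl group fixes the $u^a$, so $Z$ is Weyl invariant in $p$.

### 2.3 The instanton partition function

Let $\mathcal U^N$ be the Uhlenbeck space of framed instantons of charge $N$ on $\mathbb C^2$, for the simply connected group of $\mathfrak g$. Nekrasov's function is the generating series of the equivariant integrals $\int_{\mathcal U^N}1$.

**Theorem 2.3** ([BFN]). The sum over $N$ of the localized equivariant intersection cohomology groups of $\mathcal U^N$ is the universal Verma module of the $W$-algebra of level $-h-\epsilon_2/\epsilon_1$. The intersection pairing is the Kac–Shapovalov form, and the sum of the fundamental classes is the Whittaker vector. Both statements hold up to the $N$-th power of a normalizing constant in degree $N$.

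This specializes to $\epsilon_1=-\epsilon_2=1$. Indeed, the generators depend polynomially on $\epsilon_1,\epsilon_2$, and by Lemma 2.2 the Whittaker equations keep maximal rank there. The Kac–Shapovalov form pairs $\pi_p$ with $\pi_{-p}$, and the automorphism $-1$ of $\mathfrak h$, which preserves $V^G$, turns it into our form.

Thus (2.2) is Nekrasov's function, with the counting parameter multiplied by a nonzero constant depending only on $\mathfrak g$. The proofs below use only the definition (2.2).

## 3 The system with one irregular singularity and its formal gauge transformation

Choose $H$ in the affine Cartan subalgebra with $[H,f_i]=\sigma_if_i$, and put $f=\sum f_i$. On the loop algebra, $H$ acts as $-z\partial_z-\operatorname{ad}\sigma$. So $H+f$ is a connection with one regular and one irregular singularity, of the kind studied in [FG]. Let $N_-$ be the pro-unipotent group of the negative roots.

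**Lemma 3.1.** For non-resonant $\sigma$ there is a unique $g=g(\sigma)\in N_-$ with
$$g^{-1}Hg=H+f.\tag{3.1}$$
Its components $g_\beta$ of weight $-\beta$ are rational in $\sigma$ and regular at non-resonant points. Whenever the denominators are nonzero,
$$g=\sum_{N\ge0}\ \sum_{i_1,\dots,i_N}\frac{f_{i_1}\cdots f_{i_N}}{\sigma_{i_1}(\sigma_{i_1}+\sigma_{i_2})\cdots(\sigma_{i_1}+\dots+\sigma_{i_N})}.\tag{3.2}$$

*Proof.* The eigenvalues of $\operatorname{ad}H$ on $\operatorname{Lie}N_-$ are the numbers $\beta(\sigma)$ for positive roots $\beta$, and these are nonzero. Hence (3.1) determines $\log g$ by induction on the height. In the enveloping algebra, (3.1) reads $\beta(\sigma)g_\beta=\sum_ig_{\beta-\hat\alpha_i}f_i$, which gives (3.2). ∎

Let $N^i\subset N_-$ be the subgroup of the negative roots other than $-\hat\alpha_i$. It is normalized by the $i$-th copy of $SL_2$. In that copy, put $\dot s_i=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$.

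**Lemma 3.2.** (a) We have $g=\exp(f_i/\sigma_i)\,g'$, where $g'\in N^i$ is regular at general points of the hyperplane $\sigma_i=0$.

(b) We have $g(s_i\sigma)=\sigma_i^{h_i}\,\dot s_i\;g(\sigma)\exp(-\sigma_ie_i)$.

*Proof.* (a) The condition on $g'$ is $g'^{-1}(H+f_i)g'=H+f$. Grade $\operatorname{Lie}N^i$ by $\sum_{j\ne i}k_j$. On each graded piece, $\operatorname{ad}(H+f_i)$ has eigenvalues $\beta(\sigma)$ with $\beta\neq\hat\alpha_i$. So the same induction applies.

(b) Let $\tilde g$ be the right side. In $SL_2$,
$$\sigma_i^{h_i}\dot s_i\exp(f_i/\sigma_i)\exp(-\sigma_ie_i)=\exp(-f_i/\sigma_i),$$
so $\tilde g\in N_-$ by (a). The element $H'=\operatorname{Ad}(\dot s_i)H=H+\sigma_ih_i$ corresponds to $s_i\sigma$. Since $[e_i,f_j]=0$ for $j\ne i$,
$$\operatorname{Ad}(\exp\sigma_ie_i)(H+f)=H'+f .$$
Hence $\tilde g^{-1}H'\tilde g=H'+f$, and uniqueness gives the claim. ∎

## 4 Construction of the tau functions from the boundary value

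### 4.1 Gluing in integrable modules

In $L(\Lambda)$ put $w=gv=\sum w_\beta$, and define
$$T_\Lambda(y)=\sum_\beta(-1)^{|\beta|}\,y^\beta\,\langle w_\beta,w_\beta\rangle,\qquad y^\beta=\prod y_i^{k_i}.$$
This pairs two copies of $g$, one for each pole. Solving Toda equations by such matrix elements goes back to Kostant [Ko2] and to Leznov and Saveliev [LS].

**Proposition 4.1.** Under the boundary condition, $T_\Lambda$ is entire in $y$ and holomorphic in $\sigma$. With $y_i=e^{(\alpha_i,b)}t^{\sigma_i}$, the functions $T_i=T_{\Lambda_i}$ satisfy
$$T_iD^2T_i-(DT_i)^2=-y_i\prod_{j\ne i}T_j^{-a_{ij}}.\tag{4.1}$$

*Proof.* Every weight $\mu=\Lambda-\beta$ satisfies $(\mu,\mu)\le(\Lambda,\Lambda)$ [Kac, Prop. 11.4]. So its finite part has length $O(\sqrt{1+|\beta|})$. The same bound holds for the highest weights of the $\mathfrak{sl}_2$-strings through $\mu$, and hence for the norm of $f_i$ on this weight space.

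Let $\vartheta=\min_i\operatorname{Re}\sigma_i$. The denominators in (3.2) have modulus at least $\vartheta^NN!$. Therefore
$$\sum_{|\beta|=N}\|w_\beta\|\le C^N/\sqrt{N!},$$
locally uniformly in $\sigma$. This proves the first assertion.

The group element $g$ acts diagonally on tensor products, so $T_{\Lambda+\Lambda'}=T_\Lambda T_{\Lambda'}$. Now take $\Lambda=\Lambda_i$. By (3.1),
$$w':=\sum\beta(\sigma)w_\beta=gf_iv .$$
Let $\mathsf y$ act by $(-1)^{|\beta|}y^\beta$ in weight $\Lambda_i-\beta$. Then
$$T_i=\langle w,\mathsf yw\rangle,\qquad DT_i=\langle w,\mathsf yw'\rangle,\qquad D^2T_i=\langle w',\mathsf yw'\rangle .$$
So the left side of (4.1) is $\langle w\wedge w',\mathsf y(w\wedge w')\rangle$.

We have $w\wedge w'=g(v\wedge f_iv)$. The vector $v\wedge f_iv$ has square $1$, and it is a highest vector of weight $2\Lambda_i-\hat\alpha_i\equiv-\sum_{j\ne i}a_{ij}\Lambda_j$ modulo $\delta$. The operator $\mathsf y$ multiplies it by $-y_i$. This proves (4.1). ∎

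*Proof of Theorem 1.1(1).* Define $\tau_i$ by (1.3), with $T_i$ in place of $1+o(1)$. The identities $\sum_ja_{ij}n_j=0$ and $\sum_ja_{ij}\omega_j=\alpha_i$ turn (4.1) into (1.2). The function $\varphi=-\sum\alpha_i\log\tau_i$ has the required asymptotics.

For uniqueness, put $\psi=\varphi-(\sigma-\rho/h)\log t-b$. If $\psi\to0$, then
$$\psi(t)=\int_0^t\log(t/s)\sum_i\alpha_i\,y_i(s)\,e^{(\alpha_i,\psi(s))}\,\frac{ds}{s}.$$
For small $t$ the right side is a contraction on the set $|\psi|\le1$. ∎

### 4.2 The extremal coefficients

From now on in this section, $n_i=1$ and $w\in L(\Lambda_i)$ (completed). Put $c_\lambda(\sigma)=\langle v_\lambda,w\rangle$.

**Proposition 4.2.** We have
$$(-1)^{|\beta_\lambda|}c_\lambda(\sigma)^2=\frac{\mathcal B(\lambda-\sigma)}{\mathcal B(\sigma)}\prod_{\alpha>0}\gamma((\alpha,\sigma))^{-(\alpha,\lambda)}.$$

*Proof.* Index the coefficients by the extremal affine weights $\mu$. Lemma 3.2(b) gives $w(s_j\sigma)=\sigma_j^{h_j}\dot s_jw(\sigma)$, so
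$$c_{s_j\mu}(s_j\sigma)=\pm\,\sigma_j^{-(\hat\alpha_j,\mu)}\,c_\mu(\sigma).$$
The finite product $\prod_\beta\beta(\sigma)^{\min(0,(\beta,\mu))}$ over positive real roots obeys the same rule, because $s_j$ permutes the positive roots other than $\hat\alpha_j$. Both equal $1$ at $\mu=\Lambda_i$, so they agree up to sign. For $\mu=\Lambda_i-\beta_\lambda$ we have $(\alpha+k\delta,\mu)=(\alpha,\lambda)+k$.

The relations $\mathsf G(1+x)=\Gamma(x)\mathsf G(x)$ and $\gamma(x+1)=-x^2\gamma(x)$ give, for $m\in\mathbb Z$,
$$\frac{\mathsf G(1+x)\,\mathsf G(1-x)}{\mathsf G(1+x-m)\,\mathsf G(1-x+m)}=(-1)^{\binom m2}\gamma(x)^m\prod_{k\ge0}(k+x)^{2\min(0,k+m)}\prod_{k\ge1}(k-x)^{2\min(0,k-m)}.$$
Take $x=(\alpha,\sigma)$ and $m=(\alpha,\lambda)$, and multiply over $\alpha>0$. The products over $k$ give $c_\lambda^2$.

It remains to check the sign. We have $\sum_{\alpha>0}\binom{(\alpha,\lambda)}2=\tfrac h2\lambda^2-(\rho,\lambda)$. This vanishes at $\lambda=\omega_i$, since $(\alpha,\omega_i)\in\{0,1\}$. By (2.1) it therefore equals $|\beta_\lambda|$. ∎

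### 4.3 The Whittaker property

Identify $\pi_\lambda\subset L(\Lambda_i)$ with $\pi_{\lambda-\sigma}$ by shifting the zero modes. Constraints coming from $V^G$ appear in a different setting in [BM].

**Proposition 4.3.** Let $\sigma$ be non-resonant, and let $u\in V^G$ have degree $d\le h$. With the shifted action,
$$u[k]\,w=\delta_{dh}\,\delta_{k1}\,\bar u(\mathsf F)\,w\qquad(k\ge1).$$
Consequently, the component of $w$ in $\pi_\lambda$ is $c_\lambda(\sigma)\,W(\lambda-\sigma)$.

*Proof.* **Step 1.** Let $\mathfrak g[[s]]$ act on $V$ by $Xs^j\mapsto X_{(j)}$. This integrates to an action of $G[[s]]$. For a loop $X(z)$, the commutator formula for vertex operators says
$$[X,Y(u,z)]=Y\big(X(z+s)u,z\big).\tag{4.2}$$

The shift replaces each field $Y(X_{(-1)}v_0,z)$, $X\in\mathfrak h$, by the same field minus $(X,\sigma)/z$. On $\pi_0$, the element $(1+s/z)^{-\sigma}$ adds $(-z)^{-j}(X,\sigma)$ to $X_{(-j)}$. This is exactly the change in the field of $X_{(-j)}v_0$. So the shifted field of $u$ is
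$$Y^\sigma(u,z)=Y\big((1+s/z)^{-\sigma}u,z\big).$$

**Step 2.** Replace $f$ by $\varepsilon f$ with $\varepsilon$ formal, so that $g=\sum\varepsilon^{|\beta|}g_\beta$. Since $u$ is $G$-invariant, it is fixed by the element $g(z)$, which is constant in $s$. Therefore (4.2) gives
$$g^{-1}Y^\sigma(u,z)\,g=Y(Pu,z),\qquad P=g(z+s)^{-1}(1+s/z)^{-\sigma}g(z).$$
In the loop algebra, (3.1) reads $g^{-1}(z\partial_z+\sigma)g=z\partial_z+\sigma-\varepsilon f(z)$. Hence
$$\partial_sP=\frac{\varepsilon f(z+s)-\sigma}{z+s}\,P,\qquad P|_{s=0}=1 .$$

Write $P=\exp\sum_{j\ge1}p_js^j$. The $p_j$ are polynomials in $\varepsilon$. Substituting $s/\varepsilon$ for $s$ in the equation shows that $\varepsilon^{-j}p_j$ is a polynomial in $\varepsilon^{-1}$ with constant term $\delta_{j1}f(z)/z$.

The operator $Xs^j$ lowers the degree in $V$ by $j$. So $Pu$ is a polynomial in $\varepsilon$ of degree at most $d$, and its coefficient of $\varepsilon^d$ is $\bar u(f(z)/z)\,v_0$.

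**Step 3.** It follows that $g^{-1}u[k]g=\sum_{j=0}^d\varepsilon^jO_j$. The operator $u[k]$ lowers $|\beta|$ by $hk$, so $O_j$ lowers it by $hk-j$. Thus $O_jv=0$ unless $j=d=h$ and $k=1$.

In that case $O_h$ is the coefficient of $z^{-h-1}$ in $\bar u(f(z)/z)$. It equals $\bar u(\mathsf F)$, because $f(z)$ is conjugate to $z^{-1/h}\mathsf F$. This proves the first assertion.

The operators $u[k]$ preserve each $\pi_\lambda$. Taking $i=0$ and $\lambda=0$ produces $W(p)$ with the properties stated in Section 2.2. The last assertion follows from Lemma 2.2, as an identity of rational functions. ∎

*Proof of Theorem 1.1(2), (3).* The weights of $L(\Lambda_i)$ are $\Lambda_i-\beta_\lambda-N\delta$. We have $|\delta|=h$, $y^\delta=t$, and
$$y^{\beta_\lambda}=e^{(\omega_i-\lambda,b)}\,t^{(\lambda-\sigma)^2/2-(\omega_i-\sigma)^2/2}.$$
By Proposition 4.3,
$$T_i=\sum_\lambda(-1)^{|\beta_\lambda|}\,c_\lambda^2\;y^{\beta_\lambda}\,Z(\lambda-\sigma,t).$$
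The exponent of $t$ in (1.3) is $(\omega_i-\sigma)^2/2$, since $(\rho,\omega_i)=h\omega_i^2/2$. Proposition 4.2 now gives (1.4), and Proposition 4.1 gives absolute convergence.

As $c_\lambda\ne0$, each $Z(\lambda-\sigma,t)$ is entire. Every $p$ as in (3) is Weyl conjugate to some $\lambda-\sigma$, with $\lambda\in Q$ and $\sigma$ satisfying the boundary condition. ∎

## 5 Connection coefficients of the system with one irregular singularity

We now work in the adjoint representation, with the Hermitian form for which $E_i=F_i^*$. Multiply all $F_i$ by one phase and all $E_i$ by its inverse, so that $\operatorname{ad}\mathsf F$ has no nonzero purely imaginary eigenvalue.

Let $\mathfrak h'$ be the centralizer of $\mathsf F$. The fixed algebra of $c$ is $\mathfrak h$, and $\mathfrak h\cap\mathfrak h'=0$. So $c$ acts on $\mathfrak h'$ without nonzero fixed vectors, and $\mathfrak h\subset(\mathfrak h')^\perp=[\mathsf F,\mathfrak g]$.

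The roots $\alpha'$ of $\mathfrak h'$ with $\operatorname{Re}\alpha'(\mathsf F)>0$ define a Borel subgroup $B$. Let $v_+$ be its highest root vector. The eigenvalue $m$ of $\mathsf F$ on $v_+$ has strictly the largest real part.

### 5.1 The recessive solution

**Lemma 5.1.** Let $A(\xi)\in\mathfrak h$ satisfy $|A|+|\xi A'|\le K$ for $\xi>0$, where $K\ge1$. Then $Y'=(A/\xi-\mathsf F)Y$ has a unique solution with $e^{m\xi}Y\to v_+$ as $\xi\to+\infty$. It satisfies
$$|e^{m\xi}Y-v_+|\le CK^2/\xi\qquad\text{for }\xi\ge CK^2 .$$
For fixed $K$, it is continuous (holomorphic) in parameters if $A$ and $A'$ are.

*Proof.* Choose $S$ linear in $A$ with $[\mathsf F,S]=A$, and put $Y=e^{-m\xi}e^{S/\xi}u$. Then $u'=(m-\mathsf F+R)u$, with $R=O(K^2/\xi^2)$ for $\xi\ge K$. The condition $u\to v_+$ is equivalent to
$$u(\xi)=v_+-\int_\xi^\infty e^{(m-\mathsf F)(\xi-s)}R(s)u(s)\,ds .$$
The exponential kernel is bounded, so iteration proves all the claims. ∎

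Put $a=h\sigma-\rho$, so that $(\alpha_i,a)=h\sigma_i-1$ for all $i$. Let $Y_+$ be the solution given by Lemma 5.1 for
$$Y'=(a/\xi-\mathsf F)\,Y.\tag{5.1}$$
If $Y(\xi)$ solves (5.1), so does $cY(q\xi)$.

For a root $\mu$ of $\mathfrak h$, let $\operatorname{pr}_\mu\in\mathfrak g^*$ be the coordinate along a unit root vector. The stabilizer $P_\mu$ of the line $\mathbb C\operatorname{pr}_\mu$ is a parabolic subgroup containing $T$. The Bruhat argument in the next proof follows Lusztig [Lu].

**Lemma 5.2.** Let $\Phi_1$ be a $G$-valued solution of (5.1), with $c\,\Phi_1(q\xi)=\Phi_1(\xi)M_1$. If $M_1$ lies in a connected solvable subgroup of $P_\mu$, then $\operatorname{pr}_\mu(\Phi_1^{-1}Y_+)\ne0$.

*Proof.* The leading term of (5.1) is regular semisimple, and $a\perp\mathfrak h'$. So there is a $G$-valued solution $\Phi$ with $\Phi e^{\xi\mathsf F}\to1$ in the sector $0\le\arg\xi\le\pi$ [Bo]. Then $Y_+=\Phi v_+$. Write $c\,\Phi(q\xi)=\Phi(\xi)M$. As $\xi\to+\infty$, we have $e^{-\xi\mathsf F}Mc^{-1}e^{\xi\mathsf F}\to1$. Hence $M\in Bc$.

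The $\ell h$ roots of $\mathfrak h'$ form $\ell$ orbits under $c$. On each orbit the values $\alpha'(\mathsf F)$ form a regular $h$-gon, so $c$ makes exactly one positive root of each orbit negative. Thus $c$ has length $\ell$ in the Weyl group of $\mathfrak h'$. Since it has no fixed vector, it is a product of all the simple reflections, each taken once.

Let $B'$ be a Borel subgroup containing $M$, in relative position $x$ to $B$. Then $BxB\subset BcB\cdot BxB$. For a simple reflection $s$, the product $BsB\cdot BxB$ lies in $BsxB\cup BxB$, and it contains $BxB$ only if $sx<x$. No nonempty subword of $c$ equals $1$. So $sx<x$ for every $s$, which means that $B'$ is opposite to $B$.

Finally, write $\Phi=\Phi_1\mathcal C$, so that $M=\mathcal C^{-1}M_1\mathcal C$. By hypothesis, the line of $\operatorname{pr}_\mu\circ\,\mathcal C$ is stable under a Borel subgroup containing $M$. That subgroup is opposite to $B$, so the functional does not vanish on $v_+$. ∎

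### 5.2 The product formula

Let $g(\xi)$ be the image of $g(\sigma)$ under $f_i\mapsto(\xi/h)F_i$, $e_i\mapsto(h/\xi)E_i$. Its Taylor coefficients in $\operatorname{End}\mathfrak g$ satisfy
$$Ng_N-[a,g_N]=g_{N-1}\mathsf F.\tag{5.2}$$
So $g(\xi)$ is entire in $\xi$ and holomorphic at non-resonant $\sigma$. The function $\Phi_0=g(\xi)^{-1}\xi^a$ is a $G$-valued solution of (5.1), and $c\,\Phi_0(q\xi)=\Phi_0(\xi)e^{2\pi\mathrm i\sigma}$.

Define the connection vector $C_+(\sigma)=\Phi_0^{-1}Y_+$. Under the boundary condition, (3.2) gives $\xi^{-a}g(\xi)\xi^a\to1$ as $\xi\to0$. Hence
$$C_+=\lim_{\xi\to0}\xi^{-a}Y_+(\xi).\tag{5.3}$$

Put $\hat\alpha=\alpha$ for $\alpha>0$ and $\hat\alpha=\alpha+\delta$ for $\alpha<0$. With the product over all roots, define
$$\Gamma_\mu(\sigma)=h^{-(\mu,a)}\prod_\alpha\Gamma\big(\hat\alpha(\sigma)\big)^{\max(0,-(\alpha,\mu))}.$$

**Proposition 5.3.** There is a constant $k_+>0$ such that $|\operatorname{pr}_\mu C_+(\sigma)|=k_+\Gamma_\mu(\sigma)$ for all roots $\mu$ and all real $\sigma$ satisfying the boundary condition.

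*Proof.* Put $R_\mu=\operatorname{pr}_\mu C_+/\Gamma_\mu$, for complex $\sigma$.

**Step 1: symmetry.** The gauge transformation $\exp(h\sigma_iE_i/\xi)$ takes (5.1) for $\sigma$ to (5.1) for $s_i\sigma$. It tends to $1$ at infinity, so it takes $Y_+$ to $Y_+$. With Lemma 3.2(b), this gives
$$C_+(s_i\sigma)=(h\sigma_i)^{\alpha_i}\,\dot s_i\,C_+(\sigma).$$
Let $s_i$ act linearly on $\mu$. Replacing $(\mu,\sigma)$ by $(s_i\mu,s_i\sigma)$ then multiplies $\operatorname{pr}_\mu C_+$ by $(h\sigma_i)^{-(\alpha_i,\mu)}$ and by a constant of modulus one.

The same is true of $\Gamma_\mu$. Indeed, $s_i$ permutes the $\hat\alpha$ with $\alpha\ne\pm\alpha_i$. The factors with arguments $\sigma_i$ and $1-\sigma_i$ contribute $\pm\sigma_i^{-(\alpha_i,\mu)}$, and $(\mu,a)$ increases by $(\alpha_i,\mu)$. Therefore
$$|R_{s_i\mu}(s_i\sigma)|=|R_\mu(\sigma)|,\qquad i=0,\dots,\ell.\tag{5.4}$$

**Step 2: zeros and poles.** At non-resonant $\sigma$, $R_\mu$ is holomorphic. It is nonzero there by Lemma 5.2 applied to $\Phi_0$.

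Now take a general point of $\sigma_i=0$, and suppose $(\alpha_i,\mu)\ge0$. By Lemma 3.2(a), the solution
$$\Phi_1=\Phi_0\exp\Big(\frac{F_i}{h\sigma_i}\Big)=g'(\xi)^{-1}\,\xi^a\exp\Big(\frac{1-\xi^{h\sigma_i}}{h\sigma_i}F_i\Big)$$
is holomorphic at this point. Here the series $g'(\xi)$ converges across the hyperplane by the maximum principle.

The matrix $M_1$ lies in $T\exp(\mathbb CF_i)$ off the hyperplane, hence also on it. Since $\mu+\alpha_i$ is not a weight, $\operatorname{pr}_\mu$ is invariant under $\exp(\mathbb CF_i)$. So $\operatorname{pr}_\mu C_+=\operatorname{pr}_\mu(\Phi_1^{-1}Y_+)$ is holomorphic, and it is nonzero by Lemma 5.2. The function $\Gamma_\mu$ is also finite and nonzero at this point.

By (5.4), the conclusion extends to $(\alpha_i,\mu)<0$, and then to general points of every resonance hyperplane. The remaining set has codimension two. So $R_\mu$ is entire and has no zeros.

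**Step 3: growth.** Fix a small $d_0>0$. Suppose that $(\lambda,a)$ is at distance at least $d_0$ from $\mathbb Z$ for each nonzero difference $\lambda$ of two weights of $\mathfrak g$. Then (5.2) bounds $g(\xi_1)$ at some fixed small $\xi_1>0$.

Lemma 5.1 and Gronwall's inequality give $|Y_+(\xi_1)|\le\exp C(1+|\sigma|^2)$. Since $1/\Gamma$ has order one, we obtain
$$\log|R_\mu|\le C(1+|\sigma|^2).$$
On a unit disc in a fixed general complex direction, the excluded points lie in a bounded number of discs of radius $O(d_0)$. Some concentric circle avoids them. By the maximum principle, the bound holds for all $\sigma$.

The pluriharmonic function $\log|R_\mu|$ is therefore a polynomial. By (5.4) it is periodic under $Q$, so it is constant for real $\sigma$. The constant does not depend on $\mu$, because the Weyl group is transitive on the roots. ∎

## 6 Application to the global solutions of the $tt^*$-Toda equations

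Put $r=h\,t^{1/2h}$ and $U(\varphi)=\sum_ie^{(\alpha_i,\varphi)}$. Then (1.1) becomes $\Delta\varphi=4\nabla U(\varphi)$ for radial functions in the plane. The boundary value $(\sigma,b)$ corresponds to
$$\varphi=2a\log r+b'+o(1),\qquad b'=b-2a\log h.\tag{6.1}$$
The function $U$ has positive definite Hessian and grows exponentially. Its minimum is at the point $\varphi_*$ with $e^{(\alpha_i,\varphi_*)}=n_i/\nu$.

### 6.1 Existence and decay

**Lemma 6.1.** (a) There are $C,\kappa>0$ such that, for $r\ge2$, all global solutions satisfy
$$|\varphi-\varphi_*|+|r\varphi'|\le Ce^{-\kappa r},\qquad |\varphi_1-\varphi_2|(r)\le e^{-\kappa(r-2)}\,|\varphi_1-\varphi_2|(2).$$

(b) For each real $\sigma$ satisfying the boundary condition, there is a real $b$ such that the solution with boundary value $(\sigma,b)$ is global.

*Proof.* (a) By convexity, $u=|\varphi-\varphi_*|^2$ satisfies $\Delta u\ge8(U(\varphi)-U(\varphi_*))\ge c_1u^2$. On a unit disc with coordinate $x$, compare $u$ with the Keller–Osserman barrier $C(1-|x|^2)^{-2}$. This bounds $u$ for $r\ge2$, uniformly in the solution.

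Hence $u=|\varphi_1-\varphi_2|^2$ is bounded and satisfies $\Delta u\ge c_2u$ for $r\ge2$. For small $\kappa$, both $e^{2\kappa r}$ and $e^{-2\kappa r}$ are supersolutions. The maximum principle gives the second estimate. For the first, take $\varphi_2=\varphi_*$, integrate $(r\varphi')'=4r\nabla U$, and decrease $\kappa$.

(b) Choose a smooth radial $\varphi_0$ equal to $2a\log r$ for $r\le\frac12$ and to $\varphi_*$ for $r\ge1$. On radial $\psi\in H^1(\mathbb R^2)$, consider
$$\int_{r>0}\Big(\tfrac12|\nabla\psi|^2-(\Delta\varphi_0,\psi)+4U(\varphi_0+\psi)-4U(\varphi_*)\Big).$$
This functional is finite at $\psi=0$, because $(\alpha_i,a)>-1$. It is coercive, because $U(\varphi_0+\psi)-U(\varphi_*)$ is nonnegative everywhere and at least $c_3|\psi|^2$ for $r\ge1$. It is weakly lower semicontinuous by Fatou's lemma.

A minimizer gives a global solution $\varphi=\varphi_0+\psi$. Since $rU(\varphi)$ is integrable at $0$, $r\varphi'$ has a limit there. The limit is $2a$, because $\psi\in H^1$. The equation then gives $r\varphi'-2a=O(r^\epsilon)$ for some $\epsilon>0$, and (6.1) follows. ∎

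### 6.2 Decomposition of the linear system as $t\to0$

Let $\varphi$ be a global solution satisfying (6.1), and put $A=r\varphi'/2$. For $\xi,\zeta>0$ with $r^2=\xi\zeta$, the Toda equation is the compatibility condition of
$$\partial_\xi\Psi=(A/\xi-\mathsf F)\Psi,\qquad \partial_\zeta\Psi=-\big(\operatorname{Ad}(e^{\varphi})\mathsf E\big)\Psi.\tag{6.2}$$
At fixed $r$, this is the system with two second order poles
$$\frac{d\Psi}{d\xi}=\Big(-\mathsf F+\frac A\xi+\frac{r^2\operatorname{Ad}(e^\varphi)\mathsf E}{\xi^2}\Big)\Psi .$$

The operators $\operatorname{Ad}(e^{-\varphi_*/2})\mathsf F$ and $\operatorname{Ad}(e^{\varphi_*/2})\mathsf E$ are adjoint, and they commute because $\nabla U(\varphi_*)=0$. Hence $v_-=e^{-\varphi_*}v_+$ satisfies $\mathsf Ev_-=\bar mv_-$.

Section 5 applies with $(F_i,\alpha_i,\sigma)$ replaced by $(E_i,-\alpha_i,-\sigma)$. It gives a solution $Y_-\sim e^{-\bar m\zeta}v_-$ of $Y'=-(a/\zeta+\mathsf E)Y$. The vector $C_-=\lim_{\zeta\to0}\zeta^aY_-$ satisfies
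$$|\operatorname{pr}_\mu C_-|=k_-\,\Gamma_{-\mu}(\sigma).\tag{6.3}$$

The next statement is our counterpart of [WX, Theorem 5.3(3)]. A solution recessive at both poles is also used in [LZ].

**Proposition 6.2.** We have $C_+=e^{b'}C_-$.

*Proof.* **Step 1.** The functions $A$ and $\xi\partial_\xi A=r^2\nabla U(\varphi)$ are bounded. As $r\to0$ they tend to $a$ and $0$. So Lemma 5.1 gives a solution
$$Y(\xi,\zeta)=e^{-m\xi}\big(v_++O(1/\xi)\big)$$
of the first equation in (6.2), uniformly in $\zeta$. It tends to $Y_+(\xi)$ as $\zeta\to0$.

As $\xi\to\infty$, the transport from $\zeta_0$ to $\zeta_1$ by the second equation tends to $\exp\big((\zeta_0-\zeta_1)\operatorname{Ad}(e^{\varphi_*})\mathsf E\big)$. This multiplies $v_+$ by $e^{\bar m(\zeta_0-\zeta_1)}$. By the uniqueness in Lemma 5.1, $\Psi_1=e^{-\bar m\zeta}Y$ solves both equations.

The gauge transformation $e^{-\varphi}$ exchanges the forms of the two equations. In the same way, we get a solution $\Psi_2=e^{-m\xi}e^\varphi\tilde Y$ of (6.2). Here $\tilde Y=e^{-\bar m\zeta}(v_-+O(1/\zeta))$ uniformly in $\xi$, and $\tilde Y\to Y_-(\zeta)$ as $\xi\to0$.

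**Step 2.** On the diagonal $\xi=\zeta=r$, both solutions equal $e^{-2r\operatorname{Re}m}(v_++o(1))$. For any solution $\Psi$, the vector $e^{-\varphi/2}\Psi(r,r)$ satisfies $u'=-Lu$, where
$$L=\sum_ie^{(\alpha_i,\varphi)/2}(E_i+F_i).$$
The operator $L$ is Hermitian, with largest eigenvalue $2\operatorname{Re}m+O(e^{-\kappa r})$. So no nonzero solution is $o(e^{-2r\operatorname{Re}m})$, and $\Psi_1=\Psi_2$.

**Step 3.** Put $\chi=\xi^{-a}\Psi_1$. Then
$$\partial_\xi\chi=\Big(\frac{A-a}{\xi}-\sum_i\xi^{h\sigma_i-1}F_i\Big)\chi,\qquad \partial_\zeta\chi=-\sum_i\xi^{-(\alpha_i,a)}e^{(\alpha_i,\varphi)}E_i\,\chi .$$
On $(0,1]^2$ the coefficients are $O(\xi^{h\vartheta-1})$ and $O(\zeta^{h\vartheta-1})$, where $\vartheta=\min\sigma_i>0$. Hence $\chi$ extends continuously to $[0,1]^2$.

On the two edges, $\chi(\xi,0)=\xi^{-a}Y_+(\xi)$ and $\chi(0,\zeta)=e^{b'}\zeta^aY_-(\zeta)$. By (5.3), their values at the corner give the claim. ∎

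*Proof of Theorem 1.2(1).* For a global solution, Propositions 5.3 and 6.2 and formula (6.3) give
$$e^{(\mu,b')}=\frac{k_+}{k_-}\,\frac{\Gamma_\mu}{\Gamma_{-\mu}}=\frac{k_+}{k_-}\,h^{-2(\mu,a)}\prod_{\alpha>0}\gamma((\alpha,\sigma))^{-(\alpha,\mu)}.$$
Multiplying the identities for $\mu$ and $-\mu$ shows that $k_+=k_-$. This proves (1.5). Conversely, Lemma 6.1(b) shows that some $b$ gives a global solution, and that $b$ must be (1.5). ∎

**Remark 6.3.** For $\sigma=\rho/h$ the global solution is $\varphi\equiv\varphi_*$. Then (1.5) reduces to the known identity
$$\prod_{\alpha>0}\gamma\big((\alpha,\rho)/h\big)^{-(\alpha_i,\alpha)}=n_i/\nu$$
of [Fa]. For $\mathfrak{sl}_2$, put $s=1-2\sigma_1$. Then (1.5) gives
$$e^{-(\alpha_1,\varphi)/2}\sim2^{-3s}\,\frac{\Gamma(\frac{1-s}2)}{\Gamma(\frac{1+s}2)}\,(4r)^s,$$
which is the formula of [MTW].

### 6.3 The connection constant

We differentiate with respect to the boundary value, in the manner of Its and Prokhorov [IP].

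*Proof of Theorem 1.2(2).* Let $b$ be given by (1.5). The functions $D^2\log\tau_i=-t^{1/h}e^{(\alpha_i,\varphi)}$ are smooth for $t>0$. So all $\tau_i$ are positive, and $\varphi$ is analytic in $\sigma$. Put
$$p=D\varphi+\rho/h,\qquad \mathcal H=\tfrac12p^2-t^{1/h}U(\varphi).$$
Equation (1.1) gives
$$D\mathcal H=-t^{1/h}e^{(\alpha_0,\varphi)},\qquad t^{1/h}U=(\rho,Dp)-hD\mathcal H .$$
Both $\mathcal H$ and $D\log\tau_0$ tend to $\sigma^2/2$ as $t\to0$, so they are equal.

Let a dot denote a directional derivative in $\sigma$. We have $D(p,\dot\varphi)=(p,\dot p)+t^{1/h}\dot U$. Therefore
$$\dot{\mathcal H}=D(p,\dot\varphi)-2t^{1/h}\dot U=D\big[(p,\dot\varphi)-2(\rho,\dot p)+2h\dot{\mathcal H}\big].$$
So the quantity
$$J=\big(\log\tau_0+2(\rho,p)-2h\mathcal H\big)^{\displaystyle\cdot}-(p,\dot\varphi)$$
does not depend on $t$. Letting $t\to0$ in the series of Proposition 4.1 gives
$$J=(\log\mathcal B(\sigma))^{\displaystyle\cdot}-(\sigma,\dot b)+2(\rho-h\sigma,\dot\sigma).$$
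Now use
$$\frac d{dx}\log\big(\mathsf G(1+x)\mathsf G(1-x)\big)=1-2x+x\,\frac d{dx}\log\gamma(x),$$
together with $\sum_{\alpha>0}\alpha=2\rho$ and $\sum_{\alpha>0}(\alpha,\sigma)\alpha=h\sigma$. With (1.5), these give $J=0$.

Integrate $J=0$ along the segment from $\rho/h$ to $\sigma$, and let $t\to\infty$. By Lemma 6.1(a), $p$ stays bounded and $\dot\varphi\to0$ uniformly on the segment. The differences of $p$ and of $\mathcal H$ between the endpoints also tend to $0$. Hence
$$\tau_0(t;\sigma)/\tau_0(t;\rho/h)\to1 .$$

For $\sigma=\rho/h$ we have $\varphi\equiv\varphi_*$, so $D^2\log\tau_0=-t^{1/h}/\nu$. By (1.3), $\tau_0(t;\rho/h)$ is exactly the right side of (1.6). ∎
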